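\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\calM}{\mathcal M}
\newcommand{\calP}{\mathcal P}
\newcommand{\calX}{\mathcal X}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calS}{\mathcal S}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\gs}{\mathfrak g}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

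\title{Galois groups of Dirichlet $L$-functions over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M38; Secondary 11R18, 11R32, 11T55}

\begin{abstract}
Fix a finite field $\FF_q$ with $q\geq 1000$. We prove that, as the degree of the conductor tends to infinity, the $L$-function of almost every primitive Dirichlet character of $\FF_q[t]$, with any trivial zero removed, is irreducible over the field of values of the character. When the conductor is irreducible and the resulting polynomial has odd degree, its Galois group almost always contains the alternating group. The analogous theorems of Chavdarov, Katz, Jouve and Zywina require $q\to\infty$. Our proof of irreducibility uses no monodromy. It rests on the fact that the coefficients of a factor would be short sums of roots of unity.
\end{abstract}

\maketitle

\section{Introduction}

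\subsection{Some polynomials}\label{SS:polys}
Throughout the paper, $q\geq 1000$ is a fixed prime power. Write $\calM_j$ for the set of monic polynomials of degree $j$ in $\FF_q[t]$.

Let $Q\in\calM_n$ with $n\geq 3$, and let $\chi$ be a primitive character of $G:=(\FF_q[t]/Q)^\times$, extended by zero to $\FF_q[t]$. Its $L$-function is
\[
L(T,\chi)=\sum_{j=0}^{n-1}S_jT^j,\qquad S_j:=\sum_{a\in\calM_j}\chi(a).
\]
We call $\chi$ \emph{even} if it is trivial on $\FF_q^\times$, and \emph{odd} otherwise. An even character has a trivial zero at $T=1$, so we put
\[
P_\chi(T):=\begin{cases} L(T,\chi)/(1-T)&\text{if $\chi$ is even},\\ L(T,\chi)&\text{if $\chi$ is odd}.\end{cases}
\]
The degree $N$ of $P_\chi$ is $n-2$ in the first case and $n-1$ in the second. By Weil's theorem, the inverse roots of $P_\chi$ are algebraic integers all of whose conjugates have absolute value $\sqrt q$; see \cite{Rosen}.

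Let $m$ be the order of $\chi$. The coefficients of $P_\chi$ lie in the $m$-th cyclotomic field $K:=\QQ(\chi)$. Let $\Gal(P_\chi)$ be the Galois group of $P_\chi$ over $K$. When $P_\chi$ is separable, this is a subgroup of the symmetric group $\Sym_N$. The functional equation relates $\chi$ to $\bar\chi$ and in general does not pair up the roots of $P_\chi$. One therefore expects $\Gal(P_\chi)=\Sym_N$ for most $\chi$. We study this question as $n\to\infty$, with the field $\FF_q$ held fixed.

\subsection{Example: irreducible conductors}

\begin{theorem}\label{T:prime}
Among the primitive characters whose conductor is irreducible of degree $n$, let $\delta_0(n)$ be the proportion for which $P_\chi$ is irreducible over $\QQ(\chi)$ and the following hold:
\begin{enumerate}
\item[(i)] if $N$ is odd, then $\Gal(P_\chi)$ contains the alternating group $\Alt_N$;
\item[(ii)] if $N$ is even, then $\Gal(P_\chi)$ contains $\Alt_N$, or it preserves a partition of the roots into two equal blocks or into blocks of size two.
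\end{enumerate}
Then $\delta_0(n)=1+O((\log n)^2/n)$.
\end{theorem}

About $1/(q-1)$ of these characters are even. So for every $n$ a positive proportion have $N$ odd, and almost all of those have Galois group $\Alt_N$ or $\Sym_N$.

\subsection{General setup}\label{SS:setup}
Return to an arbitrary conductor $Q\in\calM_n$, and set $\Xi:=q^{n/\log n}$. We impose two conditions on the primitive character $\chi$.
\begin{enumerate}
\item[(a)] The order $m$ of $\chi$ is at least $q^n/\Xi$.
\item[(b)] If $a\neq b$ are monic, prime to $Q$ and of degree at most $n/10$, then the root of unity $\chi(a)/\chi(b)$ has order greater than $q^{n/10}$.
\end{enumerate}
We always take $n$ to be sufficiently large in terms of $q$. Implicit constants and $o(\cdot)$ terms may depend on $q$, but never on $Q$ or $\chi$.

\subsection{Main result}
The two conditions are enough to force irreducibility, with no averaging over the conductor.

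\begin{theorem}\label{T:main}
There is an integer $n_0$, depending only on $q$, with the following property. If $\chi$ is a primitive character with conductor of degree $n\geq n_0$ that satisfies \textup{(a)} and \textup{(b)}, then $P_\chi$ is irreducible over $\QQ(\chi)$.
\end{theorem}

\subsection{Example: all conductors}
Conditions (a) and (b) hold for almost all characters, and we obtain the following.

\begin{theorem}\label{T:all}
Among all primitive characters whose conductor has degree $n$, let $\delta(n)$ be the proportion for which $P_\chi$ is irreducible over $\QQ(\chi)$. Then $\delta(n)=1+O(n^{-1/3})$.
\end{theorem}

\begin{remark}
Several questions are left open. We do not distinguish $\Alt_N$ from $\Sym_N$, and we do not exclude the imprimitive groups in Theorem~\ref{T:prime}(ii). We have not optimized the bound $q\geq 1000$, but our argument does not reach the smallest fields. Finally, the method needs $\QQ(\chi)$ to be large, so it says nothing about families of quadratic twists.
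\end{remark}

\subsection{Some related results}
Chavdarov \cite{Chavdarov} showed that in a family with big symplectic monodromy, the proportion of Frobenius polynomials with maximal Galois group tends to $1$ as the finite field grows. Kowalski \cite{Kowalski} made this quantitative with his large sieve. For orthogonal monodromy, and in particular for twists of elliptic curves, Katz \cite{KatzReport} proved generic irreducibility, Jouve \cite{Jouve} found the Galois group up to index two, and Zywina \cite{Zywina} determined it exactly. Perret-Gentil \cite{PG} applied the large sieve to certain families of Dirichlet characters.

All of these results use equidistribution of Frobenius in finite quotients of a monodromy group. The saving in \cite{Zywina} for polynomials of degree $N$ is $q^{-1/(N^2-N+6)}$, and the saving in \cite{Kowalski} has a similar shape. Such bounds give nothing unless $\log q$ is at least of order $N^2$.

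Much less is known for fixed $q$. For quadratic characters, Ellenberg, Li and Shusterman \cite{ELS} bounded the frequency of vanishing at a given point. Koymans, Pagano and Shusterman \cite{KPS} proved that almost all imaginary quadratic characters have non-zero central value when $q\equiv1\pmod 8$. Such results exclude one prescribed factor at a time. Aubry and Blache \cite{AB} constructed, conditionally, infinitely many quadratic function fields with irreducible zeta numerator. We know of no earlier proof that almost all $L$-functions in a natural family of growing conductor over a fixed finite field are irreducible.

We borrow several ideas. Dvornicich and Zannier \cite{DZ} used Loxton's theorem on sums of roots of unity to prove Hilbert irreducibility theorems over cyclotomic fields; there the polynomial is fixed, while here its degree grows. Proving non-vanishing by averaging over the Galois conjugates of a character goes back to Rohrlich \cite{Rohrlich}. It was combined with mollifiers by Chinta \cite{Chinta} and by Khan, Mili\'cevi\'c and Ngo \cite{KMN}. In \S\ref{S:prime} we use Goss's zeta polynomials and their congruences \cite[Chapter~8]{Goss}, and we read off Galois groups from Newton polygons in the manner of Coleman \cite{Coleman}.

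\subsection{Overview}\label{SS:overview}
Let $\OO$ be the ring of integers of $K$. If $P_\chi$ is reducible over $K$, then it has a factor
\begin{equation}\label{E:A}
A(T)=\prod_{\alpha}(1-\alpha T)=\sum_{l=0}^d a_lT^l\in\OO[T]\qquad\text{with } 1\leq d\leq n/2.
\end{equation}
Theorem~\ref{T:main} thus follows from the next two propositions, in which $\chi$ is as in \S\ref{SS:setup}.

\begin{proposition}\label{P:large}
The polynomial $P_\chi$ has no factor \eqref{E:A} with $d\geq 100n/\log n$.
\end{proposition}

\begin{proposition}\label{P:small}
The polynomial $P_\chi$ has no factor \eqref{E:A} with $d\leq 100n/\log n$.
\end{proposition}

The coefficients of $A$ are cyclotomic integers with small conjugates, so they are sums of few roots of unity. We collect the facts we need about such sums in \S\ref{S:cyc}.

Proposition~\ref{P:large} is proved in \S\ref{S:large}. The high coefficients of $L(T,\chi)/A(T)$ vanish. Modulo $2$, this says that the polynomials of some degree $j<n$ are covered, modulo $Q$, by a small number of dilates of sets of polynomials of degree at most $j$. These dilates contain too few irreducible polynomials.

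Proposition~\ref{P:small} is proved in \S\ref{S:small}. We average a mollified value of $L(T,\chi)$ at the roots of $A$ over all embeddings of $K$, and find that the average is not zero. The difficulty is that the point of evaluation moves with the embedding. We control this by showing that the power sums of the $\alpha$ are congruent, modulo a large integer, to much smaller cyclotomic integers.

We deduce Theorem~\ref{T:all} in \S\ref{S:all} and Theorem~\ref{T:prime} in \S\ref{S:prime}. Appendix~\ref{S:app} records the form of the Chebotarev density theorem used in \S\ref{S:prime}.

\section{Cyclotomic integers and congruences}\label{S:cyc}

In \S\S\ref{S:cyc}--\ref{S:small} the character $\chi$ satisfies (a) and (b). Let $\bmu_k$ be the group of $k$-th roots of unity. We write $\mu$, $\phi$ and $\tau$ for the M\"obius, Euler and divisor functions, on both $\ZZ$ and $\FF_q[t]$. Let $\omega(m)$ be the number of primes dividing $m$. Since $m\leq q^n$, the usual bound for $\omega(m)$ and condition (a) give
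\begin{equation}\label{E:Xi}
2^{\omega(m)}\leq\Xi,\qquad |\ker\chi|\leq\Xi .
\end{equation}

\subsection{Lengths}
For $\beta\in\OO$, let $\|\beta\|$ be the largest absolute value of a conjugate of $\beta$. Let $\lambda(\beta)$ be the least number of elements of $\pm\bmu_m$ whose sum is $\beta$. The function $\lambda$ is subadditive and submultiplicative.

\begin{theorem}[Loxton \cite{Loxton}]\label{T:Loxton}
For every $\sigma>2$ there is a constant $C_\sigma$, independent of $m$, such that $\lambda(\beta)\leq C_\sigma\|\beta\|^\sigma$ for all $\beta\in\OO$.
\end{theorem}

Loxton allows arbitrary roots of unity, but this makes no difference. For a prime $\ell$, there is a $\ZZ[\bmu_M]$-linear retraction $\ZZ[\bmu_{M\ell}]\to\ZZ[\bmu_M]$ that maps $\bmu_{M\ell}$ into $\pm\bmu_M\cup\{0\}$. If $\ell\mid M$, send the roots of unity outside $\bmu_M$ to $0$. If $\ell\nmid M$, send $1$ to $1$, one other element of $\bmu_\ell$ to $-1$, and the rest to $0$. Now descend one prime at a time.

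In particular, for $0\leq i\leq n$,
\begin{equation}\label{E:length}
\|\beta\|\leq q^{i/2+o(n)}\quad\Longrightarrow\quad\lambda(\beta)\leq q^{i+o(n)}.
\end{equation}

For a prime $\ell$, let $\beta^{[\ell]}$ be obtained by raising each term of a shortest expression for $\beta$ to the $\ell$-th power. Then
\begin{equation}\label{E:frob}
\beta^{[\ell]}\equiv\beta^\ell\pmod{\ell\OO},\qquad \|\beta^{[\ell]}\|\leq\lambda(\beta^{[\ell]})\leq\lambda(\beta).
\end{equation}

\begin{lemma}\label{L:parity}
There is a set $\Theta\subseteq\bmu_m$ with $1\in\Theta$ and $|\Theta|\leq\Xi$ that has the following property. If a sum of elements of $\bmu_m$ lies in $2\OO$, then for each $z\in\bmu_m$ an even number of its terms lie in $z\Theta$.
\end{lemma}
\begin{proof}
For each prime $\ell\mid m$, choose $\zeta_\ell\neq1$ in $\bmu_\ell$. The element $\prod_\ell([1]-[\zeta_\ell])$ of the group ring of $\bmu_m$ over $\ZZ$ is killed by every non-faithful character. Hence it annihilates the kernel of the map from the group ring onto $\OO$. Its product with the given formal sum is therefore divisible by $2$ in the group ring. Take the coefficient of $[z]$, and let $\Theta$ consist of the products of the $\zeta_\ell^{-1}$ over all sets of primes $\ell\mid m$.
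\end{proof}

\subsection{Averages over conjugates}
We regard elements of $K$ as functions on the set of embeddings $K\hookrightarrow\CC$, and complex numbers as constant functions on this set. Let $\EE$ denote the average. If $z\in\bmu_m$ has order $k$, then $\EE(z)=\mu(k)/\phi(k)$. Hence
\begin{equation}\label{E:Ram}
\sum_{z\in\bmu_m}|\EE(z)|=2^{\omega(m)}\leq\Xi.
\end{equation}
Together with \eqref{E:Xi}, this shows that for $\beta\in\OO$ and $F\colon G\to\CC$,
\begin{equation}\label{E:flat}
\Big|\EE\Big(\beta\sum_{g\in G}F(g)\chi(g)\Big)\Big|\leq\Xi^2\,\lambda(\beta)\,\|F\|_\infty.
\end{equation}

For $\beta\in\OO$, define $c_\beta\colon\bmu_m\to\QQ$ by $c_\beta(z):=\frac{\phi(m)}{m}\EE(\beta\bar z)$. For $k\mid m$, let $E_k$ be the operator that averages a function on $\bmu_m$ over the cosets of $\bmu_k$. Write $\beta=\sum_z c(z)z$ with $c(z)\in\ZZ$. By Fourier inversion, $c_\beta$ is the projection of $c$ to the span of the faithful characters, that is,
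\begin{equation}\label{E:proj}
c_\beta={\prod}_{\ell\mid m}(1-E_\ell)\,c .
\end{equation}
Consequently
\begin{equation}\label{E:canon}
\beta=\sum_z c_\beta(z)z,\qquad \|c_\beta\|_1\leq\Xi\,\lambda(\beta),\qquad \|c_\beta\|_2^2=\frac{\phi(m)}{m}\,\EE|\beta|^2\leq\|\beta\|^2.
\end{equation}

An integer-valued function satisfies $|c|\leq c^2$. The next lemma is a substitute for this inequality.

\begin{lemma}\label{L:integral}
We have $|c_\beta|\leq\sum_k E_k(c_\beta^2)$ pointwise, where $k$ runs over the squarefree divisors of $m$.
\end{lemma}
\begin{proof}
Fix $z\in\bmu_m$. For the primes $\ell\mid m$, choose $\zeta_\ell\in\bmu_\ell$ uniformly and independently at random, and put
\[
D:=\sum_k\mu(k)\,c_\beta\Big(z\prod_{\ell\mid k}\zeta_\ell\Big).
\]
By \eqref{E:proj}, $c_\beta-c$ is a sum of functions each invariant under some $\bmu_\ell$. Such functions contribute nothing to $D$, so $D$ is an integer. Since $E_\ell c_\beta=0$ for every $\ell$, the summands of $D$ are pairwise orthogonal, and those with $k>1$ have mean zero. So $D$ has mean $c_\beta(z)$, and $D^2$ has mean $\sum_kE_k(c_\beta^2)(z)$. The lemma follows from $|D|\leq D^2$.
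\end{proof}

Let $\calX$ be the set of rational functions $a/b$ with $a$ and $b$ monic, prime to $Q$ and of degree at most $n/30$.

\begin{lemma}\label{L:dual}
For $\beta\in\OO$, we have
\[
\sum_{\xi\in\calX}|\EE(\chi(\xi)\bar\beta)|\ll n\,\EE|\beta|^2\qquad\text{and}\qquad\sum_{\xi\in\calX}|\EE(\chi(\xi)\bar\beta)|^2\ll n\,\EE|\beta|^2.
\]
\end{lemma}
\begin{proof}
We have $\EE(\chi(\xi)\bar\beta)=\frac{m}{\phi(m)}c_\beta(\chi(\xi))$. Let $\nu_k$ be the largest number of $\xi\in\calX$ for which the values $\chi(\xi)$ lie in one coset of $\bmu_k$. Condition (b) gives $\nu_k\leq1$ for $k\leq q^{n/10}$, and we always have $\nu_k\leq|\calX|\ll q^{n/15}$. By Lemma~\ref{L:integral},
\[
\sum_{\xi}|c_\beta(\chi(\xi))|\leq\|c_\beta\|_2^2\sum_k\frac{\nu_k}{k}\ll\big(n+\Xi\,q^{n/15-n/10}\big)\|c_\beta\|_2^2.
\]
The first bound now follows from \eqref{E:canon}. The second follows from \eqref{E:canon}, since $\nu_1\leq1$ and $m/\phi(m)\ll n$.
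\end{proof}

\subsection{Counting solutions of a congruence}

\begin{lemma}\label{L:lattice}
For $g\in G$, there are at most $\max\{1,q^{i+j-n}\}$ coprime pairs $(a,b)\in\calM_i\times\calM_j$ with $a\equiv gb\pmod Q$.
\end{lemma}
\begin{proof}
Fix one such pair $(a,b)$. To any solution $(a',b')$, attach $ab'-a'b$. This is a multiple of $Q$ of degree less than $i+j$. If $(a',b')$ and $(a'',b'')$ give the same multiple, then $b$ divides $b'-b''$. Hence $b'=b''$ and $a'=a''$.
\end{proof}

Let $\calP_j$ be the set of irreducible polynomials in $\calM_j$ that do not divide $Q$. For $n/2<j\leq n$, we have $|\calP_j|\sim q^j/j$.

\section{Proof of Proposition~\ref{P:large}}\label{S:large}

For a factor $A$ as in \eqref{E:A}, write $1/A(T)=\sum_{i\geq0}h_iT^i$ with $h_i\in\OO$. Weil's theorem gives
\begin{equation}\label{E:house}
\|a_l\|\leq\binom dl q^{l/2},\qquad\|h_k\|\leq\binom{k+d-1}{k}q^{k/2}.
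\end{equation}

Suppose that $d\geq100n/\log n$, and set $j:=n-\lceil d/4\rceil$. The polynomial $L(T,\chi)/A(T)$ has degree $n-1-d<j$, so
\begin{equation}\label{E:vanish}
\sum_{i=0}^j h_iS_{j-i}=0 .
\end{equation}

\subsection{Shortening modulo $2$}
Let $\Sigma_i$ be a shortest list of elements of $\bmu_m$ whose sum is congruent to $h_i$ modulo $2\OO$, and let $\lambda_i$ be its length. We take $\Sigma_0=(1)$.

\begin{lemma}\label{L:short}
We have $\sum_{i\geq0}\lambda_iq^{-i}\ll q^{0.22d}$ and $\sum_{i\leq j}\lambda_i\ll q^{2j/3+0.53d}$.
\end{lemma}
\begin{proof}
The identity $1/A=A\cdot(1/A)^2$ and \eqref{E:frob} give
\[
h_i\equiv\sum_{l+2k=i}a_l\,h_k^{[2]}\pmod{2\OO}.
\]
Hence $\lambda_i\leq\sum_{l+2k=i}\lambda(a_l)\lambda(h_k)$. We apply Theorem~\ref{T:Loxton}, the bounds \eqref{E:house}, and the inequality $\sum u^\sigma\leq(\sum u)^\sigma$ for $u\geq 0$. For $x>0$ with $q^{1/2}x^{2/\sigma}<1$, we obtain
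\[
\sum_{i\geq0}\lambda_ix^i\leq C_\sigma^2\,\Phi_\sigma(x)^d,\qquad\text{where}\quad\Phi_\sigma(x):=\bigg(\frac{1+q^{1/2}x^{1/\sigma}}{1-q^{1/2}x^{2/\sigma}}\bigg)^{\sigma}.
\]
Since $q\geq1000$,
\[
\Phi_2(q^{-1})=\Big(\frac{2}{1-q^{-1/2}}\Big)^2<4.3<q^{0.22},\qquad
\Phi_2(q^{-2/3})=q^{1/3}\Big(\frac{1+q^{-1/6}}{1-q^{-1/6}}\Big)^2<3.8\,q^{1/3}<q^{0.53}.
\]
By continuity, the bounds $q^{0.22}$ and $q^{0.53}$ remain valid for some fixed $\sigma>2$. The two claims follow on taking $x=q^{-1}$ and $x=q^{-2/3}$.
\end{proof}

\subsection{Covering the irreducible polynomials}
By \eqref{E:vanish},
\[
\sum_{i=0}^j\ \sum_{z\in\Sigma_i}\ \sum_{\substack{a\in\calM_{j-i}\\ \gcd(a,Q)=1}}z\chi(a)\in2\OO .
\]
Each $\pi\in\calP_j$ gives a term $\chi(\pi)$ with $i=0$ and $a=\pi$. By Lemma~\ref{L:parity}, some other term $z\chi(a)$ lies in $\chi(\pi)\Theta$. For this term, $a\neq\pi$ and $\deg a\leq j$, so $a$ is coprime to $\pi$. Moreover, $a\equiv g\pi\pmod Q$ for some $g\in G$ with $\chi(g)\in z^{-1}\Theta$.

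For a given $i$, there are at most $\Xi^2\lambda_i$ possibilities for $g$, by \eqref{E:Xi}. Lemmas~\ref{L:lattice} and \ref{L:short} therefore give
\[
|\calP_j|\leq\Xi^2\sum_{i=0}^j\lambda_i\big(1+q^{2j-i-n}\big)\ll\Xi^2\big(q^{2j/3+0.53d}+q^{2j-n+0.22d}\big).
\]
We have $n-j\geq d/4$. Since $d\leq n/2$, we also have $j\geq7d/4-1$. Both terms in the last bracket are thus $O(q^{j-0.03d})$. Finally $q^{0.03d}\geq\Xi^3$, so $|\calP_j|\ll q^j/\Xi$. This contradicts $|\calP_j|\sim q^j/j$. \qed

\section{Proof of Proposition~\ref{P:small}}\label{S:small}

Suppose that $A$ is a factor \eqref{E:A} with $d\leq100n/\log n$, and define $h_k$ as in \S\ref{S:large}. For $i\in\ZZ$, put $p_i:=\sum_\alpha\alpha^i$. For $i\geq0$, we have
\[
p_i\in\OO,\qquad\|p_i\|\leq d\,q^{i/2},\qquad p_{-i}=q^{-i}\bar p_i .
\]
Set
\[
y:=\lfloor n/200\rfloor,\qquad r:=n-3y,\qquad\Psi:=\frac{1}{|\calP_r|}\sum_{\pi\in\calP_r}\bar\chi(\pi).
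\]

\subsection{Power sums}
In this subsection, the implicit constants and the meaning of ``$n$ sufficiently large'' may also depend on a fixed number $B$.

\begin{lemma}\label{L:divisible}
Fix $B>0$ and let $y\leq i\leq n$. Then $p_i=\rho+R\beta$, where $R$ is an integer with $n^B\leq R\leq n^{O(1)}$, and $\rho,\beta\in\OO$ satisfy $\|\rho\|\leq q^{i/4}$.
\end{lemma}
\begin{proof}
Fix a prime $\ell\geq23$, and set $v=v_\ell:=\lfloor10^{-6}(\log n)/\ell\rfloor$. The series $H:=\sum_kh_k^{[\ell]}T^{\ell k}$ is congruent to $A^{-\ell}$ modulo $\ell$. Hence $(1-A^\ell H)^v\equiv0\pmod{\ell^v}$. Since $\sum_{i\geq1}p_iT^i=-TA'/A$, the number $p_i$ is congruent modulo $\ell^v$ to the coefficient $\rho_\ell$ of $T^i$ in
\[
-\frac{TA'}{A}\Big(1-(1-A^\ell H)^v\Big)=\sum_{b=1}^v(-1)^b\binom vb\,TA'A^{\ell b-1}H^b .
\]

We bound $\|\rho_\ell\|$. By \eqref{E:frob}, \eqref{E:house} and Theorem~\ref{T:Loxton} with $\sigma=3$,
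\[
\|h_k^{[\ell]}\|\leq C_3\big(2^{k+d}q^{k/2}\big)^3\leq C_3\,8^dq^{2k},
\]
where we may assume $C_3\geq1$. In every embedding, the coefficients of $H^b$ of degree at most $i$ therefore have absolute value at most $(C_38^d(n+1))^vq^{2i/\ell}$. The absolute values of the coefficients of $TA'A^{\ell b-1}$ sum to at most $d(1+\sqrt q)^{d\ell v}$. Since $v\ll\log n$ and $d\ell v\leq10^{-4}n$, we find that
\[
\|\rho_\ell\|\leq q^{2d\ell v+2i/\ell+o(n)}\leq q^{i/25+2i/23+o(n)}\leq q^{i/5}.
\]

The series $\sum_\ell(\log\ell)/\ell$ diverges. So there is an $\ell_1$, depending only on $B$, for which $R:=\prod_{23\leq\ell\leq\ell_1}\ell^{v_\ell}$ is at least $n^B$. Clearly $R\leq n^{O(1)}$. By the Chinese remainder theorem, $p_i$ is congruent modulo $R$ to a linear combination $\rho$ of the $\rho_\ell$ with integer coefficients in $[0,R)$. This element satisfies $\|\rho\|\leq q^{i/4}$.
\end{proof}

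\begin{lemma}\label{L:key}
Fix $B>0$. Let $i\geq y$ and $\Delta\geq0$ be integers with $i+\Delta\leq6y$, and let $\zeta\in\bmu_m$. Then
\[
q^{-\Delta}\sum_{\deg a\leq i+\Delta}\ \sum_{\deg b\leq\Delta}\tau(a)\tau(b)\,\big|\EE\big(\zeta\chi(a)\bar\chi(b)\bar p_i\big)\big|\ll n^{-B}q^i,
\]
where $a$ and $b$ run over monic polynomials.
\end{lemma}
\begin{proof}
Only $a$ and $b$ prime to $Q$ contribute, and for these $a/b\in\calX$. So the left side equals $\sum_{\xi\in\calX}w(\xi)f(\xi)$, where $f(\xi):=|\EE(\zeta\chi(\xi)\bar p_i)|$ and $w(\xi)$ collects the weights of the pairs with $a/b=\xi$.

Write $\xi=a_0/b_0$ in lowest terms, and put $\nu:=\max\{\deg b_0,\deg a_0-i\}$. The pairs in question have the form $(ga_0,gb_0)$ with $\deg g\leq\Delta-\nu$. We use the standard bound $\sum_{g\in\calM_k}\tau(g)^s\leq(k+1)^{2^s}q^k$ for $s=2$ and $s=4$. It first gives $w(\xi)\leq n^{O(1)}\tau(a_0)\tau(b_0)q^{-\nu}$. Since $\deg a_0+\deg b_0\leq i+2\nu$, it then gives
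\[
\|w\|_4^4\leq n^{O(1)}q^i.
\]
The exponents of $n$ here are absolute.

Write $p_i=\rho+R\beta$ as in Lemma~\ref{L:divisible}, with $B'$ in place of $B$. Then $\|\beta\|\leq2dq^{i/2}/R$. Applying Lemma~\ref{L:dual} to $\bar\zeta\rho$, $\bar\zeta\beta$ and $\bar\zeta p_i$, we obtain
\[
\|f\|_1\ll n\big(\|\rho\|^2+R\|\beta\|^2\big)\ll n^3q^i/R,\qquad\|f\|_2^2\ll n^3q^i .
\]
By H\"older's inequality,
\[
\sum_\xi w(\xi)f(\xi)\leq\|w\|_4\,\|f\|_1^{1/2}\,\|f\|_2^{1/2}\ll n^{O(1)}q^iR^{-1/2},
\]
again with an absolute exponent. It remains to take $B'$ large.
\end{proof}

\subsection{Sums over irreducible polynomials}
Put $S_j:=0$ for $j<0$.

\begin{lemma}\label{L:typeI}
For $0\leq j<n$, we have $\Psi S_j=S_{j-r}+\sum_{g\in G}F_j(g)\chi(g)$ with $\|F_j\|_\infty\leq q^{o(n)}\max\{q^{-r},q^{j-n}\}$.
\end{lemma}
\begin{proof}
Expand $\Psi S_j$ as a sum over pairs $(\pi,a)$. The pairs with $\pi\mid a$ give $S_{j-r}$. The others are coprime, and we group them by the class $g$ of $a/\pi$ and apply Lemma~\ref{L:lattice}.
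\end{proof}

\begin{lemma}\label{L:typeII}
For $u,v\in\OO$ and $\zeta\in\pm\bmu_m$, we have
\[
|\EE(\zeta uv\Psi)|\leq q^{-r+o(n)}\big(\|u\|\,\lambda(v)+\lambda(u)\,\|v\|\,q^{r-n/2}\big).
\]
\end{lemma}
\begin{proof}
Let $f(z)$ be the number of $\pi\in\calP_r$ with $\chi(\pi)=z$. By \eqref{E:Xi} and Lemma~\ref{L:lattice},
\[
f(z)\leq\Xi,\qquad\sum_zf(z)f(zx)\leq\Xi\,q^{2r-n}\quad\text{for }x\neq1 .
\]
Put $U:=|c_u|$ and $V:=|c_v|$. By \eqref{E:Ram} and \eqref{E:canon},
\[
|\EE(\zeta uv\Psi)|\leq\frac{\Xi}{|\calP_r|}\max_{\theta\in\bmu_m}\sum_wV(w)\sum_zU(z)f(zw\theta).
\]
The square of the inner sum is at most $\Xi^2\|U\|_2^2+W(w)$, where $W(w)$ is the sum of the off-diagonal terms. We have $\sum_wW(w)\leq\Xi\,q^{2r-n}\|U\|_1^2$. By the Cauchy--Schwarz inequality, the double sum is at most
\[
\Xi\,\|U\|_2\|V\|_1+\Xi^{1/2}q^{r-n/2}\|U\|_1\|V\|_2 .
\]
Now apply \eqref{E:canon}.
\end{proof}

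For $j$ close to $n$, we use the functional equation. Fix a non-trivial additive character of $\FF_q$. For $\theta\in\FF_q((1/t))$, let $\ee(\theta)$ be its value at the coefficient of $t^{-1}$ in $\theta$, and put $|\theta|:=q^{\deg\theta}$. Define
\[
\gs:=\sum_{g\in G}\chi(g)\ee(g/Q),\qquad D_j:=\sum_{\deg x<n-j}\chi(x)\ee(t^jx/Q),
\]
where $x$ need not be monic. These are functions on the set of embeddings of $K$, with the values of $\ee$ treated as constants. Every conjugate of $\chi$ is primitive, so $|\gs|^2=q^n$ and
\begin{equation}\label{E:Gauss}
\sum_{g\in G}\chi(g)\ee(gx/Q)=\bar\chi(x)\gs\qquad\text{for all }x\in\FF_q[t].
\end{equation}
Fourier inversion modulo $Q$ then gives, for $0\leq j<n$,
\begin{equation}\label{E:FE}
S_j=q^{j-n}\gs\overline{D_j},\qquad\gs\overline{S_j}=q^jD_j .
\end{equation}

We also need an estimate of Hayes \cite{Hayes}, in the form given in \cite[Lemmas 3 and 5]{Pollack}. Every $\theta$ with $|\theta|<1$ can be written uniquely as $b/h+\gamma$, where $h$ is monic, $\gcd(b,h)=1$, $|b|<|h|\leq q^{r/2}$ and $|\gamma|<q^{-r/2}/|h|$. For this representation,
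\begin{equation}\label{E:Hayes}
\frac{1}{|\calP_r|}\sum_{\pi\in\calP_r}\ee(\pi\theta)=\frac{\mu(h)}{\phi(h)}\,\ee(t^r\gamma)\,\mathbf 1_{|\gamma|<q^{-r}}+O(rq^{-r/4}).
\end{equation}
(Our set $\calP_r$ omits at most one irreducible polynomial, which does not affect the estimate.)

\begin{lemma}\label{L:major}
There are real numbers $w_k\ll n^2$, indexed by the monic $k$ of degree at most $2y$, such that
\[
\gs\Psi=\sum_k\frac{w_k}{|k|}\,\bar\chi(k)D_{r-\deg k}+\sum_{g\in G}F(g)\chi(g)\qquad\text{with}\quad\|F\|_\infty\leq q^{-2y+o(n)}.
\]
\end{lemma}
\begin{proof}
For $a\in\calM_r$, put
\[
\Lambda^\sharp(a):=\sum_{\deg h\leq2y}\frac{\mu(h)}{\phi(h)}\sum_{\substack{|b|<|h|\\\gcd(b,h)=1}}\ee(-ab/h),
\]
where $h$ is monic. The inner sum is the Ramanujan sum $\sum_{k\mid\gcd(a,h)}|k|\mu(h/k)$. Since $|h|/\phi(h)\ll n$, we get $\Lambda^\sharp(a)=\sum_{k\mid a,\,\deg k\leq2y}w_k$ with $w_k\ll n^2$.

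For $|\theta|<1$, we have
\[
q^{-r}\sum_{a\in\calM_r}\Lambda^\sharp(a)\ee(a\theta)=\sum_{h,b}\frac{\mu(h)}{\phi(h)}\,\ee\big(t^r(\theta-b/h)\big)\,\mathbf 1_{|\theta-b/h|<q^{-r}},
\]
with $h$ and $b$ as in the definition of $\Lambda^\sharp$. A fraction $b/h$ that contributes to the right side must be the fraction appearing in \eqref{E:Hayes}. So the right side equals the main term of \eqref{E:Hayes} when that fraction has $\deg h\leq2y$, and it is zero otherwise. In both cases, it differs from the left side of \eqref{E:Hayes} by at most $q^{-2y+o(n)}$.

Take $\theta=g/Q$, multiply by $\chi(g)$ and sum over $g\in G$. By \eqref{E:Gauss}, there is an $F$ of the stated size with
\[
\gs\Psi=q^{-r}\sum_{a\in\calM_r}\Lambda^\sharp(a)\bar\chi(a)\gs+\sum_gF(g)\chi(g).
\]
The first sum equals $q^{-r}\sum_kw_k\bar\chi(k)\gs\overline{S_{r-\deg k}}$, and \eqref{E:FE} completes the proof.
\end{proof}

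\subsection{A mollified moment}
Put $M_l:=\sum_{c\in\calM_l}\mu(c)\chi(c)$, so that $\sum_lM_lT^l=1/L(T,\chi)$. Each $\alpha$ satisfies $L(1/\alpha,\chi)=0$. Multiply this by $\alpha^r\sum_{l\leq y}M_l\alpha^{-l}$ and sum over $\alpha$. Then multiply by $\Psi$ and average. The result is
\begin{equation}\label{E:moment}
\sum_{j=0}^{n-1}\sum_{l=0}^yJ(j,l)=0,\qquad\text{where}\quad J(j,l):=\EE\big(\Psi S_jM_l\,p_{r-j-l}\big).
\end{equation}
We will show that the left side is $d+o(1)$. Since $d\geq1$, this contradiction proves Proposition~\ref{P:small}. There are at most $n^2$ terms, which we divide into four ranges.

\medskip\noindent$\bullet$ \emph{The range $j<y/2$.}

Put $i:=r-j-l$, so that $i>r-3y/2$. Divide $X^y$ by $\prod_\alpha(X-\alpha)$. The remainder $\sum_{k<d}u_kX^k$ has coefficients
\[
u_k=-\sum_{s=0}^{y-d}h_s\,a_{y-k-s},
\]
where $a_l=0$ for $l>d$. Since $d=o(n)$, the bounds \eqref{E:house} give $\|u_k\|\leq q^{y/2+o(n)}$. We have
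\[
p_i=\sum_{k<d}u_k\,p_{i-y+k},\qquad\|p_{i-y+k}\|\leq q^{(i-y)/2+o(n)} .
\]
The product $S_jM_l$ is a sum of at most $q^{r-i}$ roots of unity. By Lemma~\ref{L:typeII} and \eqref{E:length},
\[
|J(j,l)|\leq q^{o(n)}\big(q^{-y/2}+q^{(y-i)/2+r-n/2}\big)\leq q^{-y/4+o(n)}.
\]

\medskip\noindent$\bullet$ \emph{The range $j\geq y/2$ and $j+l<r$.}

Here $S_{j-r}=0$, and $\lambda(M_lp_{r-j-l})\leq q^{r-j+o(n)}$ by \eqref{E:length}. Lemma~\ref{L:typeI} and \eqref{E:flat} give
\[
|J(j,l)|\leq q^{o(n)}\max\{q^{-j},q^{r-n}\}\leq q^{-y/2+o(n)}.
\]

\medskip\noindent$\bullet$ \emph{The range $r\leq j+l\leq r+y$.}

Put $i:=j+l-r$, so that $p_{r-j-l}=q^{-i}\bar p_i$. We have $\lambda(M_l\bar p_i)\leq q^{l+i+o(n)}$ and $j-n\geq-r$. Lemma~\ref{L:typeI} and \eqref{E:flat} give
\[
\big|J(j,l)-\EE(S_{i-l}M_l\,p_{-i})\big|\leq q^{j+l-n+o(n)}\leq q^{-2y+o(n)}.
\]
For $0\leq i\leq y$, the sum $\sum_{l\leq y}S_{i-l}M_l$ is $1$ if $i=0$ and is $0$ otherwise. This range therefore contributes $p_0+o(1)=d+o(1)$.

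\medskip\noindent$\bullet$ \emph{The range $j+l>r+y$.}

Again put $i:=j+l-r$, so that $y<i<4y$. By \eqref{E:FE},
\[
J(j,l)=q^{j-n-i}\,\EE\big(\gs\Psi\,\overline{D_j}\,M_l\,\bar p_i\big).
\]
We substitute the formula of Lemma~\ref{L:major}. The sum $D_j$ has at most $q^{n-j}$ terms. So by \eqref{E:flat}, the function $F$ contributes at most $q^{l-2y+o(n)}\leq q^{-y+o(n)}$.

Now consider the terms with $\deg k=s$, where $0\leq s\leq2y$. Put $\Delta:=n-j+s$. Then
\[
i+\Delta=l+n-r+s\leq6y.
\]
Expand $D_{r-s}$ as a sum over $f$, $\overline{D_j}$ as a sum over $x$, and $M_l$ as a sum over $c$. Fix the leading coefficients of $f$ and $x$; there are $(q-1)^2$ choices, and each pulls out a factor $\zeta\in\bmu_m$. With $f$ and $x$ now monic, put $a:=cf$ and $b:=kx$. Then $\deg a\leq i+\Delta$ and $\deg b\leq\Delta$, and each pair $(a,b)$ arises at most $\tau(a)\tau(b)$ times. Each term is $\EE(\zeta\chi(a)\bar\chi(b)\bar p_i)$ times a constant that is $O(n^2q^{-i-\Delta})$. By Lemma~\ref{L:key} with $B=6$, these terms contribute $O(n^{-4})$. Summing over $s$ gives $J(j,l)\ll n^{-3}$.

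\medskip
Adding the four ranges, we find that the left side of \eqref{E:moment} is $d+o(1)$. This proves Proposition~\ref{P:small}, and hence Theorem~\ref{T:main}. \qed

\section{Proof of Theorem~\ref{T:all}}\label{S:all}

Write $Q\in\calM_n$ as $Q_0\pi_1\cdots\pi_s$, where the $\pi_i$ are the monic irreducible polynomials that divide $Q$ exactly once. Put $d_i:=\deg\pi_i$. We call $Q$ \emph{typical} if
\[
\deg Q_0\leq\sqrt n,\qquad s\leq(\log n)^2,\qquad\gcd(d_i,d_j)\leq\sqrt n\quad\text{for }i\neq j .
\]
Every irreducible $Q$ is typical.

\begin{lemma}\label{L:typical}
The number of $Q\in\calM_n$ that are not typical is $O(q^nn^{-1/3})$.
\end{lemma}
\begin{proof}
The polynomial $Q_0$ has the form $a^2b^3$, and there are $O(kq^{k/2})$ such monic polynomials of degree $k$. So the first condition fails for $O(q^{n-\sqrt n/3})$ polynomials. Since $\sum_Q\tau(Q)=(n+1)q^n$, the second fails for at most $(n+1)2^{-(\log n)^2}q^n$. The third fails for at most
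\[
q^n\sum_{e>\sqrt n}\Big(\sum_{e\mid k,\ k\leq n}\frac1k\Big)^2\ll\frac{q^n(\log n)^2}{\sqrt n}.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:ab}
\begin{enumerate}
\item[(i)] If $Q$ is typical, then at most $q^n\Xi^{-1/4}$ characters modulo $Q$ fail \textup{(a)}.
\item[(ii)] At most $q^{n/2}$ typical $Q\in\calM_n$ admit a character that satisfies \textup{(a)} but not \textup{(b)}.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q$ be typical, and take any divisors $k_i$ of $q^{d_i}-1$. Then $\gcd(k_i,k_j)\leq q^{\sqrt n}$ for $i\neq j$. Hence
\begin{equation}\label{E:lcm}
\prod_ik_i\leq\lcm(k_1,\dots,k_s)\prod_{i<j}\gcd(k_i,k_j)\leq\lcm(k_1,\dots,k_s)\,\Xi^{o(1)}.
\end{equation}
Taking $k_i=q^{d_i}-1$ shows that the exponent $E$ of $G$ is at least $q^n\Xi^{-o(1)}$. The character group of $G$ has a cyclic quotient of order $E$. In this quotient, at most $\tau(E)q^n/\Xi$ elements have order less than $q^n/\Xi$. The divisor bound $\tau(E)\leq\Xi^{\log2+o(1)}$ now gives (i).

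Suppose that $\chi$ satisfies (a), and that (b) fails for the pair $(a,b)$. Then $a/b$ has order at most $\Xi q^{n/10}$ in $G$. Let $k_i$ be its order modulo $\pi_i$. By \eqref{E:lcm}, we have $\prod_ik_i\leq X:=\Xi^2q^{n/10}$.

We count the possible $Q$. There are $O(q^{n/5})$ choices of $(a,b)$, and $q^{o(n)}$ choices of $s$ and $Q_0$. There are at most $X(1+\log X)^s$ choices of $(k_1,\dots,k_s)$. Each $\pi_i$ divides the non-zero polynomial $a^{k_i}-b^{k_i}$, so there are at most $\prod_i(nk_i)\leq n^sX$ choices of $(\pi_1,\dots,\pi_s)$. The total is $q^{2n/5+o(n)}$, which proves (ii).
\end{proof}

The generating function for the number of primitive characters with conductor of degree $n$ is $(1-qT)^2/(1-q^2T)$. So there are $(1-1/q)^2q^{2n}$ of them, and each modulus has at most $q^n$. Lemmas~\ref{L:typical} and \ref{L:ab} show that all but a proportion $O(n^{-1/3})$ satisfy (a) and (b). Theorem~\ref{T:all} now follows from Theorem~\ref{T:main}. \qed

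\section{Proof of Theorem~\ref{T:prime}}\label{S:prime}

In this section $Q$ is irreducible. By Lemma~\ref{L:ab} and Theorem~\ref{T:main}, we may discard a proportion $O(\Xi^{-1/4})$ of the characters and assume that $\chi$ satisfies (a) and that $P_\chi$ is irreducible. The order $e$ of $\ker\chi$ is then a divisor of $q^n-1$ with $e\leq\Xi$.

Let $\calS$ be the set of primes in the interval $(0.34n,0.345n)$. We will prove the following.

\begin{proposition}\label{P:order}
Let $e\leq\Xi$ be a divisor of $q^n-1$. For all but a proportion $O((\log n)^2/n)$ of the irreducible $Q\in\calM_n$, uniformly in $e$, the following holds. For every character $\chi$ modulo $Q$ with $|\ker\chi|=e$, the order of $\Gal(P_\chi)$ is divisible by a prime in $\calS$.
\end{proposition}

Let us first deduce Theorem~\ref{T:prime}. The number of characters modulo $Q$ with $|\ker\chi|=e$ does not depend on $Q$. So it suffices to consider a transitive group $\Gamma\subseteq\Sym_N$ whose order is divisible by some $s\in\calS$.

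If $\Gamma$ has $u\geq2$ blocks of size $w\geq2$, then $|\Gamma|$ divides $u!\,(w!)^u$. Hence $\max\{u,w\}\geq s>N/3$. This forces $u=2$ or $w=2$, and in particular $N$ is even.

Suppose instead that $\Gamma$ is primitive. An element of order $s$ has at most two non-trivial cycles and at least three fixed points. By a theorem of Jordan \cite[Theorem~13.10]{Wielandt}, a primitive group with such an element of prime order $s\geq5$ contains $\Alt_N$. This proves Theorem~\ref{T:prime}, given Proposition~\ref{P:order}.

\subsection{Goss's polynomials}
For an integer $k\geq1$, define
\[
z_k(T):=\sum_{a\text{ monic}}a^k\,T^{\deg a}\in\FF_q[t][[T]].
\]
Suppose that $k$ is a sum of $w$ powers of $q$, so that $w\equiv k\pmod{q-1}$. Then $a^k$ is a product of $w$ affine-linear functions of the coefficients of $a$. The sum of such a product over $\FF_q^D$ vanishes when $w<D(q-1)$. Hence $z_k$ is a polynomial of degree at most $w/(q-1)$. If $q-1$ divides $k$, then summing $a^k$ over all polynomials of degree less than $D$, with $D$ large, shows that $z_k(1)=0$.

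Put $Z_k:=z_k/(1-T)$ if $q-1$ divides $k$, and $Z_k:=z_k$ otherwise. In both cases,
\begin{equation}\label{E:degZ}
\deg_TZ_k<w/(q-1).
\end{equation}
In particular, $Z_k=1$ for $1\leq k\leq q-1$.

Let $\mathcal K$ be the fraction field of the ring of Witt vectors of $\FF_q[t]/Q$. Suppose that $\gcd(k,q^n-1)=|\ker\chi|$. The $k$-th power of the Teichm\"uller character then has the same kernel as $\chi$, so it is the image of $\chi$ under some embedding $K\hookrightarrow\mathcal K$. Under this embedding,
\begin{equation}\label{E:reduction}
P_\chi\ \text{ reduces to }\ Z_k\bmod Q .
\end{equation}

\subsection{Exponents with large Galois group}
Let $\calJ$ be the set of primes in $(0.35n,0.36n)$ that are not of the form $(v^a-1)/(v-1)$ with $v$ a prime power. Only $O(\sqrt n\log n)$ primes are excluded, so $|\calJ|\gg n/\log n$.

We use a consequence of the classification of finite simple groups \cite[\S3.5]{DM}. If a prime $j>23$ is not of the excluded form, then a transitive subgroup of $\Sym_j$ either contains $\Alt_j$ or has order dividing $j(j-1)$.

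\begin{lemma}\label{L:exponent}
Let $e\leq\Xi$ divide $q^n-1$, and let $j\in\calJ$. There is a positive integer $k\leq q^{j+o(n)}$ with $\gcd(k,q^n-1)=e$ such that $Z_k$ is separable of degree $j$ in $T$, and its Galois group over $\overline{\FF}_q(t)$ contains $\Alt_j$.
\end{lemma}
\begin{proof}
Choose a prime $j'$ with $q<j'<\sqrt n$ that does not divide $n(j-1)$. Let $b$ be the least integer with $q^b>nq$, and put
\[
W:=q^b(q^j-1)\,\frac{q^{j'}-1}{q-1}.
\]
The primes $j$ and $j'$ do not divide $n(q-1)$. Hence $W/(q-1)$ is prime to $q^n-1$.

Let $k_1$ be the integer with $1\leq k_1\leq q-1$ and $k_1\equiv e\pmod{q-1}$. There is an integer $c_0$ with $k_1+c_0W\equiv e\pmod{q^n-1}$. For $c=c_0+ec'$ with $c'\in\ZZ$, the integer $k:=k_1+cW$ is congruent to $e(1+c'W)$ modulo $q^n-1$. So $\gcd(k,q^n-1)=e$ if and only if $1+c'W$ is prime to $m=(q^n-1)/e$. Each prime dividing $m$ excludes at most one residue class for $c'$. By inclusion--exclusion, any run of more than $2^{\omega(m)}m/\phi(m)$ consecutive integers contains a suitable $c'$. We may therefore take $1\leq c\leq q^{o(n)}$, and then $k\leq q^{j+o(n)}$.

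We have $cW=q^bC(q^j-1)$ for an integer $C$ with $1\leq C\leq q^j$. The base $q$ digits of
\[
C(q^j-1)=(C-1)q^j+(q^j-C)
\]
sum to $j(q-1)$. So $k$ is a sum of at most $(j+1)(q-1)$ powers of $q$, and \eqref{E:degZ} gives $\deg_TZ_k\leq j$.

Let $D\in\{j,j'\}$, and let $v\in\calM_D$ be irreducible. Note that $q^b(q^D-1)$ divides $k-k_1$. Modulo $v^{q^b}$, we thus have $a^k\equiv a^{k_1}$ if $v\nmid a$, and $a^k\equiv0$ if $v\mid a$. It follows that $z_k\equiv(1-v^{k_1}T^D)z_{k_1}$. Since $Z_{k_1}=1$, we get
\[
Z_k\equiv1-v^{k_1}T^D\pmod{v^{q^b}}.
\]
As $q^b>nq$, the Newton polygon of $Z_k$ at a root of $v$ begins with the segment from $(0,0)$ to $(D,k_1)$. The number $D$ is a prime greater than $k_1$. So some root of $Z_k$ generates an extension of $\overline{\FF}_q(t)$ with a ramification index divisible by $D$.

Taking $D=j$ shows that $Z_k$ is irreducible of degree $j$ over $\overline{\FF}_q(t)$. It is separable because $j$ is a prime greater than $q$. Taking $D=j'$ shows that $j'$ divides the order of its Galois group. Since $j'\nmid j(j-1)$, this group contains $\Alt_j$.
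\end{proof}

\subsection{Proof of Proposition~\ref{P:order}}
For each $j\in\calJ$, fix an exponent $k$ as in Lemma~\ref{L:exponent}, and write $Z^{(j)}:=Z_k$. Its degree in $t$ is at most $nk\leq q^{0.36n+o(n)}$. For irreducible $Q\in\calM_n$, put $X_j(Q):=1$ if $Z^{(j)}\bmod Q$ is separable of degree $j$ and has an irreducible factor over $\FF_q[t]/Q$ whose degree lies in $\calS$. Otherwise put $X_j(Q):=0$.

Suppose that $X_j(Q)=1$ for some $j$, and let $\chi$ be any character modulo $Q$ with $|\ker\chi|=e$. By \eqref{E:reduction} and Hensel's lemma, $P_\chi$ has an irreducible factor over $\mathcal K$ of some degree $s\in\calS$. Hence $s$ divides $|\Gal(P_\chi)|$. It remains to bound the proportion of $Q$ for which every $X_j(Q)$ is zero.

For $s\in\calS$, let $\varphi_{j,s}\colon\Sym_j\to\ZZ$ count the cycles of length $s$. Since $j/2<s\leq j-2$, the function $\varphi_j:=\sum_{s\in\calS}\varphi_{j,s}$ takes only the values $0$ and $1$. Its average on each coset of $\Alt_j$ is
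\[
\eta:=\sum_{s\in\calS}\frac1s\gg\frac1{\log n}.
\]
Let $V_s$ be the standard representation of $\Sym_s$, of dimension $s-1$. The determinant $\det(1-g\mid V_s)$ equals $s$ if $g$ is an $s$-cycle, and it vanishes otherwise. So $s\varphi_{j,s}$ is the character of
\[
\sum_{i=0}^{s-1}(-1)^i\operatorname{Ind}_{\Sym_s\times\Sym_{j-s}}^{\Sym_j}\big({\textstyle\bigwedge^i}V_s\boxtimes1\big).
\]
The dimensions of these representations sum to $\binom js2^{s-1}\leq3^j$.

Take distinct $j_1,j_2\in\calJ$. The groups $\Alt_{j_1}$ and $\Alt_{j_2}$ are non-isomorphic, simple and non-abelian. By Goursat's lemma, the Galois group of $Z^{(j_1)}Z^{(j_2)}$ over $\overline{\FF}_q(t)$ contains $\Alt_{j_1}\times\Alt_{j_2}$. We apply Theorem~\ref{T:app} to the representations above and their tensor products. Each irreducible $Q\in\calM_n$ has $n$ roots in $\FF_{q^n}$, and only $O(q^{n/2})$ elements of $\FF_{q^n}$ lie in a proper subfield containing $\FF_q$. We find that the averages of $X_{j_1}$ and of $X_{j_1}X_{j_2}$ over $Q$ are $\eta$ and $\eta^2$, respectively, up to an error of at most
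\[
9^{0.36n}\,q^{0.36n-n/2+o(n)}.
\]
This error is exponentially small in $n$, because $9^{0.36}<2.3<q^{0.14}$.

The sum $\sum_{j\in\calJ}X_j$ therefore has mean $\eta|\calJ|+o(1)$ and variance $O(\eta|\calJ|)$. By Chebyshev's inequality, it vanishes for a proportion $O(1/(\eta|\calJ|))=O((\log n)^2/n)$ of the polynomials $Q$. \qed

\appendix

\section{Equidistribution}\label{S:app}

For $i=1,2$, let $Z_i\in\FF_q[t][T]$ be separable in $T$ and irreducible over $\overline{\FF}_q(t)$. Suppose that $Z_i$ has degree $j_i\leq n$ in $T$ and degree at most $H$ in $t$, where $H\geq1$. Let $U\subseteq\mathbb A^1$ be the complement of the zeros of their leading coefficients and discriminants. It omits $O(nH)$ geometric points.

The action on the roots gives a homomorphism $\pi_1(U)\to\Sym_{j_1}\times\Sym_{j_2}$. Let $\Gamma$ be the image of the geometric fundamental group. Let $\mathcal C$ be the coset of $\Gamma$ that contains the Frobenius elements of the points of $U(\FF_{q^n})$.

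\begin{theorem}\label{T:app}
For every representation $\rho$ of $\Sym_{j_1}\times\Sym_{j_2}$ in characteristic zero,
\[
\sum_{u\in U(\FF_{q^n})}\tr\rho(\Frob_u)=\frac{q^n}{|\Gamma|}\sum_{g\in\mathcal C}\tr\rho(g)+O\big(nH\,q^{n/2}\dim\rho\big).
\]
\end{theorem}
\begin{proof}
We view $\rho$ as a lisse $\ell$-adic sheaf of weight $0$ on $U$, and use the standard facts in \cite[Chapters 1--3]{KatzGKM}. In the Lefschetz trace formula, $H^0_c$ vanishes and $H^2_c$ gives the main term. The eigenvalues on $H^1_c$ have absolute value at most $q^{n/2}$. So it suffices to show that $\dim H^1_c\ll nH\dim\rho$.

The curve $Z_i=0$ has geometric genus $g_i\leq nH$. By the Riemann--Hurwitz and conductor--discriminant formulas, the Swan conductors of its permutation representation sum to at most $2g_i-2+2j_i\ll nH$. The direct sum of the two permutation representations is faithful. Hence, at each point, every break of $\rho$ is at most the Swan conductor of this direct sum. The Swan conductors of $\rho$ therefore sum to $O(nH\dim\rho)$. The Grothendieck--Ogg--Shafarevich formula gives the required bound.
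\end{proof}

\end{document}
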